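\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{step}{Step}

\def\dd{\mathrm{d}}
\def\ee{\mathrm{e}}
\def\ii{\mathrm{i}}
\def\eps{\varepsilon}
\def\Rr{\mathbb{R}}
\def\Tt{\mathbb{T}}
\def\Zz{\mathbb{Z}}
\def\GGG{\mathcal{G}}
\def\MMM{\mathcal{M}}
\def\NNN{\mathcal{N}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Uniformity in flat manifolds of every dimension]
{Uniformity in cube-covering systems\\ and in flat manifolds of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Beck, Chen and Yang proved that almost every geodesic in an $n$-cube $3$-manifold with barriers is equidistributed, provided that the barriers repeat locally.
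We remove this hypothesis.
More generally, in a connected finite cover of a torus of any dimension, branched in codimension~$2$, all the geodesics in almost every direction are equidistributed.
The main step extends the ergodicity part of the Kerckhoff--Masur--Smillie theorem to polyhedral translation manifolds of every dimension.
The same argument determines the invariant functions and the eigenfunctions of billiard flow in an arbitrary polyhedron.
\end{abstract}

\maketitle

\section{Analog of the Kerckhoff--Masur--Smillie theorem}\label{sec1}

Beck, Chen and Yang \cite{BCY1} study the following $3$-dimensional version of the $2$-circle problem of Veech~\cite{V}.
Put $n\ge2$ unit cubes in a row along the $x$-axis, and read $x$ modulo~$n$ and $y,z$ modulo~$1$.
Write $\Tt^d=\Rr^d/\Zz^d$, and color each of the faces $\{i\}\times\Tt^2$ red and green.
A particle moves with velocity $(1,\alpha_1,\alpha_2)$ and passes freely through green points.
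On reaching a red point, it jumps in the direction $(-1,0,0)$ to the next red point, possibly the same one, and resumes its motion there.
The resulting space is an \textit{$n$-cube $3$-manifold with barriers}, and the paths are its geodesics.
A half-infinite geodesic is \textit{equidistributed} if the proportion of time that it spends in any Jordan measurable set tends to the relative volume of that set.

By \cite[Theorems 4 and~5]{BCY1}, almost every geodesic is equidistributed under three conditions.
The colored regions are polygons, or have piecewise smooth boundaries of a restricted kind.
Every face has a green part of positive area.
Finally, there is \textit{local repetition}: all $n$ faces share a piece of red--green boundary, with the same colors on its two sides.
The last condition drives the proof, because splitting along such a piece permutes the cubes cyclically.
We show that it is not needed.

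\begin{theorem}\label{thm1}
Let $\MMM$ be an $n$-cube $3$-manifold with barriers.
Suppose that on each face the green part has positive area, and that its boundary is contained in finitely many curves of finite length.
Then for almost every $(\alpha_1,\alpha_2)\in\Rr^2$, every half-infinite geodesic with direction $(1,\alpha_1,\alpha_2)$ is equidistributed in~$\MMM$.
\end{theorem}

A \textit{Kronecker vector} is one whose coordinates are linearly independent over the rationals.
The examples in \cite[Section~1]{BCY1} show that some Kronecker directions may have to be excluded in Theorem~\ref{thm1}.

Neither the dimension nor the particular rule for the jumps matters.
Let $d\ge2$.
Call a closed subset of $\Rr^d$ or $\Tt^d$ \textit{thin} if its $r$-neighborhood has volume $O(r^2)$ as $r\to0$.
By a \textit{cube-covering system} we mean a finite covering $\pi:\MMM\to\Tt^d\setminus\Sigma$, where $\Sigma$ is thin.
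A half-infinite geodesic with direction $v$ is a continuous lift of a path $y+tv$, restricted to those $t\ge0$ for which $y+tv\notin\Sigma$.
Thus a geodesic that runs into $\Sigma$ may resume on any sheet.

\begin{theorem}\label{thm2}
Let $\MMM$ be a connected cube-covering system of dimension $d\ge2$.
Then for almost every $v\in\Rr^d$, every half-infinite geodesic with direction $v$ is equidistributed in~$\MMM$.
\end{theorem}

Connectedness is clearly necessary.
Theorem~\ref{thm2} applies to every finite polycube translation $3$-manifold, that is, to every connected manifold obtained from finitely many unit cubes by identifying faces in pairs by translations.
The Open Problem of \cite{BCY2} asks for equidistribution in these manifolds in every Kronecker direction, and Theorem~\ref{thm2} gives it in almost every direction.
Density is proved in~\cite{BCY4}.
Earlier results on equidistribution in dimension~$3$ concern products of a surface with a circle, and special coverings of such products \cite{ABHH,BCY2,BCY3}.
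See also \cite{CC} for extensions of rotations of $\Tt^2$ under Diophantine conditions.

We can also dispense with the torus.
A \textit{translation manifold} is a manifold without boundary, with an atlas of charts in $\Rr^d$ whose transition maps are translations.
We call it \textit{thin} if it has finite volume, and if the set of points from which some geodesic cannot be continued for length $r$ has volume $O(r^2)$.
For the basic example, take finitely many convex polytopes, identify oppositely oriented facets in pairs by translations, and delete the faces of dimension at most $d-2$.
Here a geodesic of length $r$ can be stopped only if it starts within $O(r)$ of a deleted face.

An \textit{eigenfunction} of a measure-preserving flow $\Phi_t$, with eigenvalue $\theta\in\Rr$, is a non-zero $f\in L^2$ such that $f\circ\Phi_t=\ee^{\ii\theta t}f$ for every~$t$.
The flow is \textit{weakly mixing} if all its eigenfunctions are constant.
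An \textit{affine character} of a translation manifold is a non-zero function which, for some $\xi\in\Rr^d$, is a multiple of $\ee^{\ii\xi\cdot x}$ in every connected chart.
It is an eigenfunction in every direction.

\begin{theorem}\label{thm3}
Let $\MMM$ be a connected thin translation manifold of dimension $d\ge2$.
Then for almost every $v\in\Rr^d$, the flow in direction $v$ is ergodic with respect to volume, and all its eigenfunctions are affine characters.
In particular, the flow is weakly mixing in almost every direction if and only if $\MMM$ has no non-constant affine character.
\end{theorem}

For compact translation surfaces, ergodicity is due to Kerckhoff, Masur and Smillie~\cite{KMS}, and the criterion for weak mixing to Arana-Herrera, Chaika and Forni~\cite{ACF}.
Both works use dynamics on moduli spaces of surfaces.

We turn to billiards, which are treated in \cite[Theorem~3]{BCY1} for a box of two cubes with a barrier between them.
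A \textit{flat table} is a bounded connected open set $\Omega\subset\Rr^d$, together with a thin set $\Sigma\subset\partial\Omega$, such that $\partial\Omega$ coincides with a hyperplane near each point of $\partial\Omega\setminus\Sigma$.
These hyperplanes are the \textit{walls}.
Every polyhedron, convex or not, is a flat table.
We may also insert finitely many flat barriers with thin edges, in any position, as long as the table stays connected.
Let $G$ be the closed subgroup of $O(d)$ generated by the linear parts of the reflections in the walls.
Billiard flow acts on $\Omega\times S^{d-1}$ and preserves the product of volume and surface measure.

\begin{theorem}\label{thm4}
Let $\Omega\subset\Rr^d$ be a flat table, where $d\ge2$.
Then the invariant functions of billiard flow in $L^2(\Omega\times S^{d-1})$ are precisely the $G$-invariant functions of the direction alone, and there is no non-zero eigenvalue.
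Consequently:

\emph{(i)} Almost every billiard orbit is equidistributed in~$\Omega$.

\emph{(ii)} The flow is weakly mixing if $G$ is infinite and irreducible on~$\Rr^d$, and it is not ergodic otherwise.
\end{theorem}

For a simplex, $G$ is always irreducible, since the $d+1$ normals span $\Rr^d$ and cannot be split into two mutually orthogonal families.
Hence billiard flow is weakly mixing in every simplex with a dihedral angle that is an irrational multiple of~$\pi$.
This includes the motion at fixed energy of elastic point masses $m_1,\ldots,m_d$ on a segment, whenever $\pi^{-1}\arctan\sqrt{m_1/m_2}$ is irrational.
For irrational triangles, ergodicity and weak mixing were proved recently by OpenAI \cite{O1,O2}.
The analysis in those papers uses little that is special to triangles, so the substance of Theorem~\ref{thm4} is the case $d\ge3$.

All four theorems come from one statement about commuting vector fields, Theorem~\ref{thm5} below.
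We approximate an invariant function so that the product of the $L^2$ norms of its derivatives along and across the flow is small, and then apply an inequality that involves many slopes at once.
The closest earlier argument is that of \cite{O1}, which builds on Forni and Moll~\cite{FM}.
It bounds the gradient of an angular Fourier coefficient on a flat surface by such a product, uses tubes whose length is reciprocal to their width, and gains from the continuity of translation in~$L^2$.
All three features appear here, and Lemma~\ref{lem31} is the counterpart of the energy estimate there.
Harmonic analysis in the direction variable goes back to Forni~\cite{F}.
What we add is a form of the inequality for any two commuting fields, an estimate for the singularities that is invariant under area-preserving linear maps, and the use of the classical logarithmic cutoff in a stretched metric.
The cutoff makes the product tend to zero, instead of merely staying bounded.
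As no step refers to a compact surface, the argument applies in every dimension, and also to frame bundles and products.

We do not prove unique ergodicity in the generality of Theorem~\ref{thm3}, although \cite{KMS} does so for surfaces.
Nor do we obtain an analog of Masur's bound \cite{M} for the Hausdorff dimension of the exceptional directions, and the Open Problem of \cite{BCY2} remains open for individual directions.
On the other hand, when all the faces have the same coloring, no regularity of the barrier is needed at all.
We show this in Section~\ref{sec6}.

\section{Preparation for the proof of Theorems \ref{thm1}--\ref{thm4}}\label{sec2}

Let $\NNN$ be a second countable smooth manifold without boundary, and let $\mu$ be a finite measure on $\NNN$ with smooth positive density.
A \textit{local $\Rr^d$-action} is a family of commuting smooth vector fields $X_1,\ldots,X_d$ on $\NNN$ whose local flows preserve~$\mu$.
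The fields need not be complete or linearly independent.
Unlabeled norms and inner products are those of $L^2(\mu)$.
We write $e_1,\ldots,e_d$ for the standard basis of~$\Rr^d$, and $\lambda_2$ for area.

For $w\in\Rr^d$, put $X_w=w_1X_1+\ldots+w_dX_d$.
Let $x+w$ be the point reached from $x$ by following $X_w$ for unit time, and let $D(x)$ be the set of $w$ for which this point exists.
The set of pairs $(x,w)$ with $w\in D(x)$ is open, and $D(x)$ is star-shaped about~$0$.
The map $x\mapsto x+w$ is a measure-preserving diffeomorphism between open subsets of~$\NNN$, with inverse $x\mapsto x+(-w)$.

As the fields commute, $x+(w+z)=(x+w)+z$ for $w\in D(x)$ and all small~$z$.
Thus $t\mapsto x+(w+tz)$ is an integral curve of $X_z$ wherever it is defined, and
\begin{equation}\label{eq2.1}
(x+w)+(w'-w)=x+w'
\quad\mbox{if the segment $[w,w']$ lies in $D(x)$}.
\end{equation}
The distance to the singularities is measured by
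\begin{displaymath}
\rho(x)=\min\{1,\inf\{\vert w\vert:w\notin D(x)\}\}.
\end{displaymath}
This function is positive and lower semicontinuous.
By \eqref{eq2.1} we have $\rho(x+w)\ge\rho(x)-\vert w\vert$, and so by symmetry
\begin{equation}\label{eq2.2}
\vert\rho(x+w)-\rho(x)\vert\le\vert w\vert,
\quad
w\in D(x).
\end{equation}
We say that the action is \textit{$C$-thin}, or simply \textit{thin}, if
\begin{displaymath}
\mu(\{\rho<r\})\le Cr^2,
\quad
0<r\le1.
\end{displaymath}
In that case any pair $(X_a,X_b)$, with $a,b\in\Rr^d$, is a thin local $\Rr^2$-action, with a constant that at first sight depends on the lengths of $a$ and~$b$.
The following lemma, proved in Section~\ref{sec4}, shows that only area matters.

\begin{lemma}\label{lem21}
For a $C$-thin local $\Rr^2$-action and any open ellipse $E\subset\Rr^2$ centered at~$0$, we have
\begin{displaymath}
\mu(\{x:E\not\subset D(x)\})\le9C\lambda_2(E).
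\end{displaymath}
In particular, $(X_a,X_b)$ is $9\pi C$-thin whenever $a,b\in\Rr^2$ and $\det(a,b)=1$.
\end{lemma}

Consider a thin local $\Rr^d$-action with $d\ge2$, and let $v\in\Rr^d$.
In a plane containing~$v$, any segment $[-Sv,Sv]$ lies in ellipses of arbitrarily small area.
By Lemma~\ref{lem21}, almost every integral curve of $X_v$ is therefore defined for all time.
We obtain a measure-preserving flow, the \textit{$v$-flow}, and a strongly continuous unitary group on $L^2(\mu)$.
Let $P_v$ be the orthogonal projection onto its invariant functions.

\begin{theorem}\label{thm5}
Consider a thin local $\Rr^d$-action, where $d\ge2$.
For almost every $v\in\Rr^d$, the following hold in the sense of distributions.

\emph{(i)} Every $f\in L^2(\mu)$ invariant under the $v$-flow satisfies $X_jf=0$ for all~$j$.

\emph{(ii)} For every eigenfunction $f$ of the $v$-flow, there exists $\xi\in\Rr^d$ such that $X_jf=\ii\xi_jf$ for all~$j$.
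The eigenvalue is $\xi\cdot v$.
\end{theorem}

If the fields are complete, this follows from the spectral theorem, as in Pugh and Shub~\cite{PS}.
In general the flows in different directions do not commute, and there is no joint spectral resolution.

\section{Proof of Theorem~\ref{thm5}}\label{sec3}

\begin{step}
We reduce (i) to the following assertion.
If $(A,B)$ is a thin local $\Rr^2$-action and $\varphi\in C_c^\infty(\NNN)$ is real, then
\begin{equation}\label{eq3.1}
P_{(1,\alpha)}(B\varphi)=0
\quad\mbox{for almost every $\alpha\in\Rr$}.
\end{equation}

Indeed, for fixed $j$ and~$\varphi$, the function $v\mapsto\Vert P_v(X_j\varphi)\Vert$ on $\Rr^d$ is Borel, by the mean ergodic theorem.
By \eqref{eq3.1} with $(A,B)=(X_a,X_j)$, it vanishes almost everywhere on each line $a+\Rr e_j$, and hence almost everywhere on~$\Rr^d$.
The set of all the functions $X_j\varphi$ is separable in $L^2(\mu)$.
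So for almost every~$v$, the projection $P_v$ annihilates all of them.
Every invariant function is then orthogonal to every $X_j\varphi$, and this is~(i).
\end{step}

\begin{step}
Call a Borel function $u:\NNN\to\Rr$ \textit{tame} if $w\mapsto u(x+w)$ is smooth near $0$ for every~$x$, and each of its partial derivatives at $w=0$, including that of order zero, is a bounded function of~$x$.
This notion does not depend on the choice of basis in~$\Rr^2$.
By \eqref{eq2.1}, the tame functions form an algebra on which $A$ and $B$ act as commuting derivations.
Real functions in $C_c^\infty(\NNN)$ are tame.

If $u$ is tame, then $\int u(x+tw)\,\dd\mu(x)$ is independent of~$t$.
Differentiating, with the help of bounded convergence, we obtain $\int X_wu\,\dd\mu=0$.
We may therefore integrate by parts, and for tame $u$ and $u'$ we have
\begin{equation}\label{eq3.2}
\langle Au,Bu'\rangle=-\langle u,ABu'\rangle=\langle Bu,Au'\rangle.
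\end{equation}
This symmetry links the different slopes.

\begin{lemma}\label{lem31}
Let $I$ be a bounded interval, and let $u_\alpha$, $\alpha\in I$, be tame.
Suppose that $p_\alpha=(A+\alpha B)u_\alpha$ and $q_\alpha=Bu_\alpha$ are Borel and square integrable on $I\times\NNN$.
Then
\begin{displaymath}
\left\Vert\int_Iq_\alpha\,\dd\alpha\right\Vert^2
\le2\pi\left(\int_I\Vert p_\alpha\Vert^2\,\dd\alpha\right)^{1/2}\left(\int_I\Vert q_\alpha\Vert^2\,\dd\alpha\right)^{1/2}.
\end{displaymath}
\end{lemma}

\begin{proof}
It follows from \eqref{eq3.2} that
\begin{equation}\label{eq3.3}
(\alpha-\beta)\langle q_\alpha,q_\beta\rangle=\langle p_\alpha,q_\beta\rangle-\langle q_\alpha,p_\beta\rangle.
\end{equation}
For $\tau>0$, the kernel $Q_\tau(t)=t/(t^2+\tau^2)$ has Fourier transform $-\pi\ii\sgn(s)\ee^{-2\pi\tau\vert s\vert}$.
Plancherel's theorem gives Hilbert's inequality
\begin{displaymath}
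\left\vert\int_I\int_IQ_\tau(\alpha-\beta)a(\alpha)b(\beta)\,\dd\alpha\,\dd\beta\right\vert
\le\pi\Vert a\Vert_{L^2(I)}\Vert b\Vert_{L^2(I)}.
\end{displaymath}
Multiply \eqref{eq3.3} by $Q_\tau(\alpha-\beta)$ and integrate over $I\times I$.
To each of the two terms on the right, apply Hilbert's inequality for fixed $x\in\NNN$, and then the Cauchy--Schwarz inequality in~$x$.
This gives the stated upper bound for
\begin{displaymath}
\int_I\int_I\frac{(\alpha-\beta)^2}{(\alpha-\beta)^2+\tau^2}\langle q_\alpha,q_\beta\rangle\,\dd\alpha\,\dd\beta.
\end{displaymath}
Now let $\tau\to0$ and use dominated convergence.
\end{proof}
\end{step}

\begin{step}
Invariant functions need not be tame.
We prove the following approximation result in Section~\ref{sec4}.
It is essential that the constant $K$ depends on the action only through~$C$.

\begin{lemma}\label{lem32}
For every $C>0$ and $\eps>0$, there exists $K=K(C,\eps)$ with the following property.
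Let $(X_1,X_2)$ be a $C$-thin local $\Rr^2$-action, let $f:\NNN\to[-1,1]$ be Borel and constant on every integral curve of~$X_1$, and put
\begin{displaymath}
\omega=\sup_{\vert t\vert\le1}\Vert f(\cdot+te_2)-f\Vert.
\end{displaymath}
Then there is a tame function~$u$, given by the formula \eqref{eq4.1}, such that
\begin{displaymath}
\Vert u-f\Vert\le\eps+\omega,
\quad
\Vert X_1u\Vert\le\eps,
\quad
\Vert X_2u\Vert\le\eps+K\omega.
\end{displaymath}
\end{lemma}
\end{step}

\begin{step}
We now prove \eqref{eq3.1}.
Let $(A,B)$ be $C$-thin, and normalize $\varphi$ so that $\vert B\varphi\vert\le1$.
Put
\begin{displaymath}
f_\alpha(x)=\limsup_{S\to\infty}\frac{1}{S}\int_0^S(B\varphi)(x+t(1,\alpha))\,\dd t
\end{displaymath}
if the integral curve exists for all $t\ge0$, and put $f_\alpha(x)=0$ otherwise.
This is a Borel function of $(\alpha,x)$ with values in $[-1,1]$, and it is constant on every integral curve of $A+\alpha B$.
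By the ergodic theorem, $f_\alpha=P_{(1,\alpha)}(B\varphi)$ almost everywhere.

Fix an interval $I$ of length~$1$.
For $T\ge1$, let
\begin{displaymath}
\omega_\alpha(T)=\sup_{\vert t\vert\le1/T}\Vert f_\alpha(\cdot+te_2)-f_\alpha\Vert,
\quad
W_T=\left(\int_I\omega_\alpha(T)^2\,\dd\alpha\right)^{1/2}.
\end{displaymath}
The flow of $B$ is strongly continuous.
So the supremum may be taken over rational~$t$, and $\omega_\alpha(T)\to0$ as $T\to\infty$ for each~$\alpha$.
By bounded convergence,
\begin{equation}\label{eq3.4}
W_T\to0
\quad\mbox{as $T\to\infty$}.
\end{equation}

Fix $\eps>0$, and let $K=K(9\pi C,\eps)$.
By Lemma~\ref{lem21}, the stretched action
\begin{displaymath}
(T(A+\alpha B),T^{-1}B)
\end{displaymath}
is $9\pi C$-thin for all $T$ and~$\alpha$.
Applying Lemma~\ref{lem32} to this action and to~$f_\alpha$, we obtain tame functions $u_\alpha$ such that
\begin{gather*}
\Vert u_\alpha-f_\alpha\Vert\le\eps+\omega_\alpha(T),
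\\
\Vert(A+\alpha B)u_\alpha\Vert\le\frac{\eps}{T},
\quad
\Vert Bu_\alpha\Vert\le T(\eps+K\omega_\alpha(T)).
\end{gather*}
The function $\rho$ of the stretched action is lower semicontinuous in $(\alpha,x)$.
Hence \eqref{eq4.1} shows that $u_\alpha(x)$ is Borel in $(\alpha,x)$, and so are its derivatives, as limits of difference quotients.
In Lemma~\ref{lem31} the factors $T$ and $1/T$ now cancel, and
\begin{displaymath}
\left\Vert\int_IBu_\alpha\,\dd\alpha\right\Vert^2\le2\pi\eps(\eps+KW_T).
\end{displaymath}
Since $\Vert f_\alpha\Vert^2=\langle f_\alpha,B\varphi\rangle$, it follows that
\begin{align*}
\int_I\Vert f_\alpha\Vert^2\,\dd\alpha
&=\int_I\langle f_\alpha-u_\alpha,B\varphi\rangle\,\dd\alpha-\left\langle\int_IBu_\alpha\,\dd\alpha,\varphi\right\rangle
\\
&\le(\eps+W_T)\Vert B\varphi\Vert+(2\pi\eps(\eps+KW_T))^{1/2}\Vert\varphi\Vert.
\end{align*}
Let $T\to\infty$, using \eqref{eq3.4}, and then let $\eps\to0$.
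We conclude that $\Vert f_\alpha\Vert=0$ for almost every $\alpha\in I$.
This proves \eqref{eq3.1}, and hence~(i).
\end{step}

\begin{step}
To prove (ii), consider the diagonal action $(x,y)+w=(x+w,y+w)$ on $\NNN\times\NNN$.
It has $\rho(x,y)=\min\{\rho(x),\rho(y)\}$, and so it is thin.
Thus (i) holds for it for almost every~$v$.
Take such a~$v$, and let $f$ be an eigenfunction of the $v$-flow on~$\NNN$, with eigenvalue~$\theta$.
Then $f(x)\overline{f(y)}$ is invariant under the diagonal $v$-flow.
Write $\ell(\varphi)=\int f\varphi\,\dd\mu$.
Testing (i) against $\varphi(x)\psi(y)$, where $\varphi,\psi\in C_c^\infty(\NNN)$ are real, we find that
\begin{displaymath}
\ell(X_j\varphi)\overline{\ell(\psi)}+\ell(\varphi)\overline{\ell(X_j\psi)}=0.
\end{displaymath}
Fix $\psi$ with $\ell(\psi)\ne0$, and put $c_j=\overline{\ell(X_j\psi)/\ell(\psi)}$.
Then $-\ell(X_j\varphi)=c_j\ell(\varphi)$ for all~$\varphi$, which means that $X_jf=c_jf$.
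The choice $\varphi=\psi$ gives $c_j=-\overline{c_j}$, so $c_j=\ii\xi_j$ with $\xi_j$ real.
Finally, differentiating $\int f(x)\varphi(x-tv)\,\dd\mu=\ee^{\ii\theta t}\ell(\varphi)$ at $t=0$ gives $X_vf=\ii\theta f$, whence $\theta=\xi\cdot v$.
Theorem~\ref{thm5} is proved.
\end{step}

\section{Proof of Lemmas \ref{lem21} and~\ref{lem32}}\label{sec4}

\begin{proof}[Proof of Lemma~\ref{lem21}]
For $0<r\le1/3$, let
\begin{displaymath}
Z_r=\bigcup_{p\in E\cap r\Zz^2}\{x:p\in D(x)\mbox{ and }\rho(x+p)<3r\}.
\end{displaymath}
The maps $x\mapsto x+p$ are injective and preserve~$\mu$.
Hence $\mu(Z_r)\le9Cr^2\vert E\cap r\Zz^2\vert$, and this bound tends to $9C\lambda_2(E)$ as $r\to0$.
By Fatou's lemma, it suffices to show that any $x$ with $E\not\subset D(x)$ lies in $Z_r$ for all small~$r$.

Let $E'\subset E$ be the largest open dilate of $E$ contained in $D(x)$.
As $D(x)$ is open, the boundary of $E'$ contains a point $w\notin D(x)$.
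For all small~$r$, the ellipse $E'$ contains an open disk of radius $r$ tangent to its boundary at~$w$.
This disk contains a point $p\in r\Zz^2$, and $\vert w-p\vert<2r$.
Suppose that $\rho(x+p)\ge3r$.
Then
\begin{displaymath}
s\mapsto(x+p)+(sw-p)
\end{displaymath}
is an integral curve of $X_w$ defined for all $s$ near~$1$.
For $s<1$ it equals $x+sw$, by \eqref{eq2.1} and the convexity of~$E'$.
So the integral curve of $X_w$ from $x$ extends beyond time~$1$, contrary to $w\notin D(x)$.
Hence $x\in Z_r$.

For the last assertion, take $E=\{sa+tb:s^2+t^2<r^2\}$, of area~$\pi r^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem32}]
Choose $0<\delta\le1/8$ so small that, with $L=\log(1/\delta)$,
\begin{displaymath}
48C/L\le\eps^2
\quad\mbox{and}\quad
4\delta\sqrt{C}\le\eps.
\end{displaymath}
Put $h=\delta^2/4$.
Fix a smooth function $\kappa\ge0$ on $\Rr^2$ with integral $1$ and with support in the disk $\vert w\vert<h$, and let $K=\int\vert\partial_2\kappa\vert$.
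Let $\chi(x)=\eta(\rho(x))$, where
\begin{displaymath}
\eta(r)=\left\{\begin{array}{ll}
0,&\mbox{if $r\le\delta^2$},\\
L^{-1}\log(r/\delta^2),&\mbox{if $\delta^2\le r\le\delta$},\\
1,&\mbox{if $r\ge\delta$}.
\end{array}\right.
\end{displaymath}
Define
\begin{equation}\label{eq4.1}
u(x)=\left\{\begin{array}{ll}
\displaystyle\int\chi(x+w)f(x+w)\kappa(w)\,\dd w,&\mbox{if $\rho(x)>2h$},\\
0,&\mbox{otherwise}.
\end{array}\right.
\end{equation}

We first check that $u$ is tame.
By \eqref{eq2.2}, it vanishes wherever $\rho\le3h$.
So if $\rho(x)\le2h$, then $u(x+z)=0$ for all small~$z$.
From now on let $\rho(x)>2h$, and for $\vert w\vert<2h$ write $\chi_x(w)=\chi(x+w)$ and $f_x(w)=f(x+w)$.
By \eqref{eq2.1} and \eqref{eq2.2}, for all small $z$ we have
\begin{equation}\label{eq4.2}
u(x+z)=\int_{\vert w\vert<2h}\chi_x(w)f_x(w)\kappa(w-z)\,\dd w.
\end{equation}
This is smooth in~$z$, and its derivatives are bounded by the $L^1$ norms of those of~$\kappa$.
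Thus $u$ is tame.

Next, put
\begin{displaymath}
\Lambda(x)=\frac{2}{L\rho(x)}
\quad\mbox{if $2h<\rho(x)<2\delta$},
\end{displaymath}
and $\Lambda(x)=0$ otherwise.
We claim that $\chi_x$ is Lipschitz with constant $\Lambda(x)$.
By \eqref{eq2.1} and \eqref{eq2.2}, the function $w\mapsto\rho(x+w)$ is $1$-Lipschitz on $\vert w\vert<2h$, with values within $2h$ of $\rho(x)$.
If $r$ is within $2h$ of $\rho(x)$ and $4h\le r\le\delta$, then $\rho(x)\le3r/2<2\delta$, and so $1/(Lr)\le\Lambda(x)$.
Since $\eta'(r)=1/(Lr)$ inside $[4h,\delta]$ and $\eta'(r)=0$ outside, the claim follows.

The set where $\Lambda\ne0$ is covered by the shells $\{r\le\rho<2r\}$ with $r=2^jh<2\delta$ and $j\ge1$.
There are at most $\log_2(8/\delta)\le3L$ of them.
Each has measure at most $4Cr^2$, and on it $\Lambda\le2/(Lr)$.
Hence
\begin{equation}\label{eq4.3}
\Vert\Lambda\Vert^2\le3L\cdot\frac{16C}{L^2}\le\eps^2.
\end{equation}

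The invariance of $f$ and \eqref{eq2.1} give $f_x(w)=f(x+w_2e_2)$, which does not depend on~$w_1$.
Differentiating \eqref{eq4.2} and integrating by parts in~$w_1$, we obtain
\begin{displaymath}
X_1u(x)=-\int\chi_xf_x\,\partial_1\kappa\,\dd w=\int(\partial_1\chi_x)f_x\kappa\,\dd w.
\end{displaymath}
Thus $\vert X_1u\vert\le\Lambda$, and $\Vert X_1u\Vert\le\eps$.
In the other direction,
\begin{displaymath}
X_2u(x)=f(x)\int(\partial_2\chi_x)\kappa\,\dd w-\int\chi_x\,(f_x-f(x))\,\partial_2\kappa\,\dd w,
\end{displaymath}
so that
\begin{displaymath}
\vert X_2u(x)\vert\le\Lambda(x)+\int\vert f(x+w_2e_2)-f(x)\vert\,\vert\partial_2\kappa(w)\vert\,\dd w.
\end{displaymath}
Minkowski's inequality and \eqref{eq4.3} give $\Vert X_2u\Vert\le\eps+K\omega$.

Finally, if $\rho(x)\ge2\delta$, then $\chi_x=1$, and
\begin{displaymath}
\vert u(x)-f(x)\vert\le\int\vert f(x+w_2e_2)-f(x)\vert\,\kappa(w)\,\dd w.
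\end{displaymath}
The rest of $\NNN$ has measure at most $4C\delta^2$, and there $\vert u-f\vert\le2$.
Therefore $\Vert u-f\Vert\le\omega+4\delta\sqrt{C}\le\omega+\eps$.
\end{proof}

\section{Establishing Theorems \ref{thm1}--\ref{thm4}}\label{sec5}

\begin{proof}[Proof of Theorem~\ref{thm3}]
The coordinate vector fields form a thin local $\Rr^d$-action on~$\MMM$.
Let $v$ satisfy the conclusions of Theorem~\ref{thm5}.
By (i), an invariant function has zero gradient, and so it is constant on the connected manifold~$\MMM$.
By (ii), for any eigenfunction $f$ there is a vector $\xi$ such that $\ee^{-\ii\xi\cdot x}f$ has zero gradient in every chart.
Thus $f$ is an affine character.
\end{proof}

The passage to every starting point is a version of an argument of Furstenberg~\cite{Fu}.
Such a step is also indicated in \cite[Section~3]{BCY1}.

\begin{lemma}\label{lem51}
Let $\pi:\MMM\to\Tt^d\setminus\Sigma$ be a finite covering, where $\Sigma$ is closed, and let $v$ be a Kronecker vector.
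Suppose that the line $y+\Rr v$ avoids $\Sigma$ for almost every $y\in\Tt^d$, and that the $v$-flow on $\MMM$ is ergodic.
Then every half-infinite geodesic with direction $v$ is equidistributed in~$\MMM$.
\end{lemma}

\begin{proof}
Let $\gamma$ be such a geodesic, lying over $y_0+tv$.
For $S>0$, the set $\Sigma_S=\Sigma-[0,S]v$ is compact and has measure zero.
In particular, the times at which $\gamma$ is undefined have density zero, by the Kronecker--Weyl theorem.
Let $g:\MMM\to[-1,1]$ be continuous with mean zero, and interpret $g(\gamma(t))$ as $0$ at those times.
It suffices to show that the time averages of $g(\gamma(t))$ tend to~$0$.

Put $H_S=1$ on~$\Sigma_S$, and elsewhere put
\begin{displaymath}
H_S(y)=\sum_{\pi(x)=y}\vert g_S(x)\vert,
\quad\mbox{where}\quad
g_S(x)=\frac{1}{S}\int_0^Sg(x+sv)\,\dd s.
\end{displaymath}
Then $H_S$ is bounded, and continuous outside~$\Sigma_S$, so it is Riemann integrable.
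For every $t\ge0$, we have
\begin{displaymath}
\left\vert\frac{1}{S}\int_0^Sg(\gamma(t+s))\,\dd s\right\vert\le H_S(y_0+tv).
\end{displaymath}
Averaging over $t$ and using the Kronecker--Weyl theorem, we obtain
\begin{displaymath}
\limsup_{T\to\infty}\left\vert\frac{1}{T}\int_0^Tg(\gamma(t))\,\dd t\right\vert
\le\int_{\Tt^d}H_S(y)\,\dd y=\Vert g_S\Vert_{L^1(\MMM)}.
\end{displaymath}
By ergodicity, the right hand side tends to $0$ as $S\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Paths in $\Tt^d\setminus\Sigma$ lift to~$\MMM$, and therefore $\rho(x)\ge\min\{1,\dist(\pi(x),\Sigma)\}$.
So $\MMM$ is a thin translation manifold, and in each direction almost every line avoids~$\Sigma$.
Almost every $v$ is a Kronecker vector.
Now apply Theorem~\ref{thm3} and Lemma~\ref{lem51}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $\Gamma\subset\Tt^2$ be the union of the boundaries of the $n$ green sets, and let $\Sigma=\{0\}\times\Gamma\subset\Tt^3$.
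This closed set can be covered by $O(1/r)$ balls of radius~$r$, so it is thin.
Over any point of~$\Tt^2$, the jump rule fixes the green faces and permutes the red faces cyclically.
Hence the rule for passing from one cube to another is a permutation of the cubes, and this permutation is locally constant outside~$\Gamma$.
After removal of the points over~$\Sigma$, the space $\MMM$ is thus an $n$-sheeted covering of $\Tt^3\setminus\Sigma$.
Each face has a green point outside the null set~$\Gamma$, and this point joins the two adjacent cubes.
So the covering is connected, and Theorem~\ref{thm2} applies.
Its conclusion is unchanged when $v$ is multiplied by a positive number, and therefore holds for almost every $v$ of the form $(1,\alpha_1,\alpha_2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm4}]
We first double the table.
Take two copies $\Omega^+$ and $\Omega^-$ of~$\Omega$.
A small ball about a point of $\partial\Omega\setminus\Sigma$ meets $\Omega$ in one or two half-balls.
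For each half-ball, glue its two copies along their flat face.
As a chart, use the identity on the copy in $\Omega^+$ and the reflection in the wall on the copy in~$\Omega^-$.
This gives a flat manifold $\MMM$ of finite volume, and almost all of its geodesics project to billiard paths.
The part of $\MMM$ over any compact subset of $\overline{\Omega}\setminus\Sigma$ is compact.
Hence a geodesic starting over $x$ can be continued for any length less than $\dist(x,\Sigma)$.

Let $\NNN$ be the frame bundle of~$\MMM$, consisting of the pairs $(x,k)$ where $k:\Rr^d\to T_x\MMM$ is a linear isometry.
Let $\mu$ be given in charts by the product of volume and Haar measure.
The formula $(x,k)+w=(x+kw,k)$, for small~$w$, does not depend on the chart.
It defines a local $\Rr^d$-action, which is thin by the previous paragraph.
For $q\in O(d)$, the map $J_q(x,k)=(x,kq)$ preserves~$\mu$, and
\begin{equation}\label{eq5.1}
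X_{qw}(f\circ J_q)=(X_wf)\circ J_q.
\end{equation}
Thus the set of $v$ for which Theorem~\ref{thm5}(ii) holds is invariant under $O(d)$.
It is also invariant under positive scaling and has full measure, so it contains~$e_1$.

Let $F\in L^2(\Omega\times S^{d-1})$ be an eigenfunction of billiard flow, with eigenvalue~$\theta$, possibly zero.
Let $f(x,k)$ be the value of $F$ at the projection of the tangent vector $(x,ke_1)$.
Then $f$ is an eigenfunction of the $e_1$-flow, and so $X_jf=\ii\xi_jf$ with $\xi_1=\theta$.
For $q=\diag(1,-1,\ldots,-1)$ we have $f\circ J_q=f$, and \eqref{eq5.1} gives $\xi_2=\ldots=\xi_d=0$.
It follows that in every connected chart, $\ee^{-\ii\theta x\cdot ke_1}f(x,k)$ is independent of~$x$.
The chart $\Omega^+$ shows that
\begin{displaymath}
F(x,v)=c(v)\ee^{\ii\theta x\cdot v}
\end{displaymath}
for some non-zero $c\in L^2(S^{d-1})$.

Now let $\sigma(x)=Rx+b$ be the reflection in a wall, and write $v=ke_1$.
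In a chart across this wall, $f$ equals $F(x,v)$ on one side and $F(\sigma(x),Rv)$ on the other.
Hence
\begin{equation}\label{eq5.2}
c(Rv)\ee^{\ii\theta\sigma(x)\cdot Rv}=c(v)\ee^{\ii\theta x\cdot v}
\quad\mbox{for almost every $v$}.
\end{equation}
This holds for every $x\in\Rr^d$, because $\sigma(x)\cdot Rv-x\cdot v$ does not depend on~$x$.

If $\theta=0$, then \eqref{eq5.2} says that $c$ is invariant under every~$R$.
As $O(d)$ acts continuously on $L^2(S^{d-1})$, the function $c$ is $G$-invariant.
Conversely, the direction of a billiard path stays in one $G$-orbit, so every $G$-invariant function of the direction is invariant under the flow.

Suppose that $\theta\ne0$, and consider
\begin{displaymath}
\Psi(x)=\int_{S^{d-1}}c(v)\ee^{\ii\theta x\cdot v}\,\dd v,
\quad
x\in\Rr^d.
\end{displaymath}
Since $d\ge2$, this function tends to $0$ at infinity, by stationary phase if $c$ is smooth and by approximation in $L^1$ in general.
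By \eqref{eq5.2}, it is invariant under the group generated by the reflections~$\sigma$.
Unfolding an infinite billiard path, we see that the images of the bounded set $\overline{\Omega}$ under this group cover a half-line.
So every orbit of this group of isometries is unbounded, and $\Psi=0$.
The uniqueness theorem for Fourier transforms of measures gives $c=0$, a contradiction.

To prove (i), let $g$ be continuous on $\overline{\Omega}$ with mean zero over~$\Omega$.
Then $g$ is orthogonal to all functions of the direction, and so to all invariant functions.
By the ergodic theorem, its time averages tend to $0$ along almost every orbit.
It remains to let $g$ run through a countable dense family.

To prove (ii), we use the theorem of Eaton and Perlman \cite{EP}: if the closed subgroup of $O(d)$ generated by a set of reflections is infinite and irreducible, then it equals $O(d)$.
In that case all eigenfunctions are constant.
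If $G$ is finite or reducible, then it is not transitive on~$S^{d-1}$, and the distance from $v$ to a fixed $G$-orbit is a non-constant invariant function.
\end{proof}

\section{Measurable barriers}\label{sec6}

We return to $n$-cube $3$-manifolds in which all the faces have the same coloring, as in \cite[Theorem~1]{BCY1}.
Here the green set may be arbitrary.
The proof keeps the idea from \cite{BCY1} of finding two nearby orbits that are split exactly once, but finds them by a second moment estimate.

\begin{theorem}\label{thm6}
Let $\MMM$ be an $n$-cube $3$-manifold with barriers in which every face has the same green part, a Borel set $\GGG\subset\Tt^2$ of positive area.
Then for almost every $\alpha\in\Rr^2$, the flow in direction $(1,\alpha)$ is ergodic.
If the boundary of $\GGG$ has area zero, then for almost every~$\alpha$, every half-infinite geodesic in this direction is equidistributed in~$\MMM$.
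\end{theorem}

\begin{proof}
The second assertion follows from the first and Lemma~\ref{lem51}, applied with $\Sigma=\{0\}\times\partial\GGG$.

Let $g$ be the characteristic function of~$\GGG$.
The flow is the suspension, with constant roof, of the map
\begin{displaymath}
(i,y)\mapsto(i+g(y+\alpha),y+\alpha)
\end{displaymath}
on $(\Zz/n\Zz)\times\Tt^2$.
Let $\mathcal{E}\subset\Tt^2$ be the set of $\alpha$ for which $(1,\alpha)$ is a Kronecker vector and this map is not ergodic.
By the mean ergodic theorem, $\mathcal{E}$ is a Borel set.
We must show that $c=\lambda_2(\mathcal{E})/2$ is zero.

For $\alpha\in\mathcal{E}$, expand a non-constant invariant function in the characters of $\Zz/n\Zz$.
As translation by $\alpha$ is ergodic on~$\Tt^2$, we obtain an $n$-th root of unity $\zeta\ne1$ and a measurable function $F$ of modulus~$1$, both depending on~$\alpha$, such that
\begin{equation}\label{eq6.1}
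F(y)=\zeta^{g(y+\alpha)}F(y+\alpha)
\quad\mbox{for almost every $y$}.
\end{equation}
If $\lambda_2(\GGG)=1$, this is impossible, since $k\cdot\alpha$ is irrational for every non-zero $k\in\Zz^2$.

Suppose then that $0<\lambda_2(\GGG)<1$ and $c>0$.
For $h\in\Rr^2$, let
\begin{displaymath}
E_h=\{y:g(y+h)\ne g(y)\},
\quad
a_h=\lambda_2(E_h).
\end{displaymath}
Then $a_h\to0$ as $h\to0$.
Since $g$ is not almost everywhere constant, we can let $h\to0$ along a sequence on which $a_h>0$.
Put $m=\lfloor c/a_h\rfloor$, so that $ma_h\to c$, and let
\begin{displaymath}
Z(y,\alpha)=\vert\{j=1,\ldots,m:y+j\alpha\in E_h\}\vert.
\end{displaymath}
For every~$\alpha$, the integral of $Z$ over $y$ is~$ma_h$.
For $j\ne j'$, the map $(y,\alpha)\mapsto(y+j\alpha,y+j'\alpha)$ is a surjective endomorphism of~$\Tt^4$, and so preserves Haar measure.
Hence the integral of $Z(Z-1)$ over $\Tt^4$ is at most $(ma_h)^2$.
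The characteristic function of $\{Z=1\}$ is at least $Z-Z(Z-1)$.
Therefore
\begin{equation}\label{eq6.2}
\int_{\mathcal{E}}\lambda_2(\{y:Z(y,\alpha)=1\})\,\dd\alpha\ge2c\,ma_h-(ma_h)^2\to c^2.
\end{equation}

Now fix $\alpha\in\mathcal{E}$, and iterate \eqref{eq6.1} $m$ times, starting from $y$ and from $y+h$.
For almost every $y$ with $Z(y,\alpha)=1$, we obtain
\begin{displaymath}
\frac{F(y+h)}{F(y)}=\zeta^{\pm1}\frac{F(y+m\alpha+h)}{F(y+m\alpha)},
\end{displaymath}
and so
\begin{displaymath}
\vert1-\zeta\vert\le\vert F(y+h)-F(y)\vert+\vert F(y+m\alpha+h)-F(y+m\alpha)\vert.
\end{displaymath}
It follows that
\begin{displaymath}
\lambda_2(\{y:Z(y,\alpha)=1\})\le\frac{2\Vert F(\cdot+h)-F\Vert_{L^1(\Tt^2)}}{\vert1-\zeta\vert}\to0
\quad\mbox{as $h\to0$}.
\end{displaymath}
By bounded convergence, the left hand side of \eqref{eq6.2} tends to~$0$.
This contradicts $c>0$.
\end{proof}

\end{document}
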